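\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{thI}{Theorem I}
\newtheorem*{thII}{Theorem II}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newcommand{\Hop}{\mathcal H_{op}}
\newcommand{\Hcl}{\mathcal H_{cl}}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Pc}{\mathcal P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Boundary Fields, Sewing Constraints and the Bulk]{Boundary Fields, Sewing Constraints and the Bulk of a Unitary Conformal Field Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

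\begin{abstract}
In rational conformal field theory the algebra of boundary fields determines a solution of all open-closed sewing constraints. We prove the corresponding statement for unitary theories, with no rationality assumption and no chiral symmetry beyond the Virasoro algebra. Every unitary solution of Segal's axioms on discs extends to a unitary open-closed theory on all world sheets with physical boundary, in every genus. The minimal extension is unique and its bulk Hamiltonian is non-negative. A bulk vacuum and a discrete bulk spectrum are not assumed. The main step is that reflection positivity along intervals implies reflection positivity along circles. Cardy's condition and Cardy's bound on the boundary spectrum follow. For compact theories we also show that the genus one sewing constraint is redundant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The correlators of a two dimensional conformal field theory (CFT) with boundary have to be compatible with cutting world sheets along intervals and along circles. These sewing constraints go back to Cardy \cite{Car}, Lewellen \cite{Lew} and Segal \cite{Seg}. For rational theories their solution rests on one principle: the boundary fields determine everything else. A special symmetric Frobenius algebra of boundary fields gives correlators on all world sheets \cite{FRS}, the solution is unique \cite{FFRS}, and solutions correspond to Cardy algebras \cite{KR,KLR}. String-net constructions of these solutions were given by Schweigert and Yang \cite{SY} and by Traube \cite{Tra}, who lists the removal of rationality among the open ends. For finite logarithmic theories see \cite{FS,Woi}. All of these works need a finite tensor category.

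A general unitary CFT has no such category, and its bulk may have continuous spectrum and no vacuum. Liouville theory with boundary has been constructed by probabilistic methods, see \cite{GRW}. Gui \cite{Gui} associates a Minkowskian open-closed theory with any conformal net, and Henriques and Tener \cite{HT} associate a genus zero functorial theory with its vacuum sector. In these two works the starting point is a local chiral algebra. Boundary fields are in general not mutually local, and Gui leaves this case open. Maz\'a\v c \cite{Maz} has recently put forward the general statement that unitary boundary data solving the crossing equations come from a unique bulk theory, consistent in every genus.

In this paper we prove this statement for boundary data given in Segal's form. A \emph{boundary theory} (Definition \ref{defbt}) consists of a Hilbert space $\Hop$ with a unitary Virasoro action and of amplitudes for discs, which are compatible with cutting a disc into two discs. It contains no closed states, and no Cardy condition is imposed. Our first main result, stated precisely as Theorem \ref{main1}, is

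\begin{thI}
Every boundary theory extends to a unitary solution of the open-closed sewing constraints on all world sheets, of arbitrary genus, each of whose components has physical boundary. The extension is unique if the closed state space $\Hcl$ is generated by boundary states with field insertions. The Hamiltonian on $\Hcl$ is non-negative.
\end{thI}

The generating states form a dense subspace of $\Hcl$, and each of them carries a piece of physical boundary. So their correlators on closed surfaces of any genus are finite, satisfy crossing on the sphere, and are modular covariant on the torus. Closed surfaces without insertions have to be left out, since already for a non-compact free boson the torus amplitude diverges. Theorem I also gives Cardy's condition and the bound $\Tr e^{-\beta L_0}=O(e^{\pi^2c/6\beta})$ as $\beta\to0$ for every boundary theory (Corollary \ref{cardy}).

Call a theory \emph{compact} if it has discrete bulk spectrum and a unique bulk vacuum. The second main result (Theorem \ref{main2}) shows that for such theories our construction returns the usual bulk.

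\begin{thII}
Let a compact unitary open-closed CFT be given in genus zero. Then its closed state space is the space $\Hcl$ of Theorem I. The theory extends uniquely to all world sheets, including closed ones, and is determined by its disc amplitudes.
\end{thII}

In particular the modularity constraint, relation R32 in \cite{Tra}, follows here from the planar constraints.

The difficulty in Theorem I is that the inner product of closed states, which is dictated by the annulus, is not visibly positive. We prove positivity in three steps. An iterated Schwarz inequality gives energy bounds for boundary fields with an arbitrarily small loss in the exponent. The loss is small enough to construct commuting von Neumann algebras for the two halves of the strip. The annulus amplitude then becomes the trace of a completely positive map, and such a trace is non-negative.

Several ingredients are taken from earlier work. Damping a field with the local energy density is the idea of Carpi, Tanimoto and Weiner \cite{CTW}, who assume optimal energy bounds. Our commutator argument is modelled on \cite{DF}. The modular description of $e^{-\ell L_0}$ is due to Buchholz, D'Antoni and Longo \cite{BDL}, and the trace inequality is an analogue of reflection positivity for quantum spin systems \cite{FILS}. Shrinking holes, used for Theorem II, is familiar from \cite{HW,BR}.

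Section \ref{sec2} collects analytic preliminaries. Section \ref{sec3} defines boundary theories and extends them to higher genus. Section \ref{sec4} constructs the local algebras, and section \ref{sec5} contains the proofs of the main theorems.

\section{Analytic Preliminaries}\label{sec2}

\subsection{Virasoro Representations}

Let $\mathcal H$ carry a unitary representation of the Virasoro algebra with central charge $c$ and diagonalizable $L_0\ge0$. Put $\Lambda=1+L_0$ and $\Dc=\bigcap_m\operatorname{dom}\Lambda^m$. For a smooth real function $f=\sum\hat f_me^{im\theta}$ on $\R/2\pi\Z$, viewed as a vector field, put $T(f)=\sum\hat f_mL_m$. We use the following facts \cite{GW,TL,FH}.

\begin{enumerate}[label=(V\arabic*)]
\item $T(f)$ is essentially self-adjoint on $\Dc$, and $\|\Lambda^mT(f)\psi\|\le C_m\|f\|_{C^{m+3}}\|\Lambda^{m+1}\psi\|$. Up to a scalar, $i[T(f),T(g)]=T(f'g-fg')$. The unitaries $e^{isT(f)}$ act smoothly on $\Dc$ and generate a projective representation $U$ of the universal cover of $\mathrm{Diff}_+(S^1)$. Up to a scalar, $U(\gamma)T(f)U(\gamma)^*=T(\gamma_*f)$. This scalar depends only on the restriction of $f$ to the support of $\gamma$.
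\item If $f>0$, then $T(f)=U(\gamma)(\lambda L_0+\kappa)U(\gamma)^*$, where $(\gamma^{-1})'=\lambda/f$ and
\[
\frac1\lambda=\frac1{2\pi}\int\frac{d\theta}{f},\qquad
\kappa=\frac c{24}(\hat f_0-\lambda)-\frac c{48\pi}\int\frac{f'^2}{f}\,d\theta .
\]
\item If $f\ge0$, then $f'^2\le2\|f''\|_\infty f$, and hence $T(f)\ge-\frac c{12}\|f''\|_\infty$.
\end{enumerate}

\subsection{Positive Kernels}

Let $\Mc$ be a von Neumann algebra on $\mathcal H$ with a cyclic and separating vector $\Omega$ and modular objects $\Delta,J$. Its natural cone is the closure of $\{aJaJ\Omega: a\in\Mc\}$, and also the closure of $\Delta^{1/4}\Mc_+\Omega$. It is self-dual and is preserved by every $aJaJ$ \cite{Ara,Tak}. Write $\Pc_n$ for the natural cone of $\Mc\otimes M_n(\mathbb C)$, a set of $n\times n$ matrices with entries in $\mathcal H$. It contains the matrices $(a_\alpha Ja_\beta\Omega)$, and it is the closure of the set of matrices $(\Delta^{1/4}a_{\alpha\beta}\Omega)$ with $(a_{\alpha\beta})\ge0$.

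\begin{defn}
A family $(O_{ij})_{i,j\in X}$ of bounded operators, $X$ finite, is a \emph{positive kernel} if for every $n$ and every map $i:\{1,\dots,n\}\to X$ the map $(\xi_{\alpha\beta})\mapsto(O_{i(\alpha)i(\beta)}\xi_{\alpha\beta})$ preserves $\Pc_n$.
\end{defn}

The families $O_{ij}=a_iJa_jJ$ with $a_i\in\Mc$ are positive kernels. Entrywise products and weak limits of positive kernels are positive kernels. We regard a single operator as a constant family.

\begin{lem}\label{trace}
Let $E$ and $(O_{ij})$ be positive kernels consisting of Hilbert--Schmidt operators. Then $\sum_{i,j}\Tr(E^*O_{ij})\ge0$.
\end{lem}
\begin{proof}
For a Hilbert--Schmidt operator $O$ define $\hat O\in\mathcal H\otimes\mathcal H$ by $\la\xi\otimes\eta,\hat O\ra=\la\xi,OJ\eta\ra$. Then $\la\hat E,\hat O\ra=\Tr(E^*O)$. By Kaplansky's density theorem, the natural cone of $\Mc\otimes\Mc'$ is the closure of the set of vectors
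\[
q=\sum_{\alpha,\beta}a_\alpha Ja_\beta\Omega\otimes Jb_\alpha Jb_\beta\Omega,\qquad a_\alpha,b_\alpha\in\Mc .
\]
We have $\la q,\sum\hat O_{ij}\ra=\sum_{i,j,\alpha,\beta}\la a_\alpha Ja_\beta\Omega,O_{ij}b_\alpha Jb_\beta\Omega\ra$. This is the inner product of two elements of a cone $\Pc_n$, indexed by the pairs $(i,\alpha)$, so it is non-negative. By self-duality $\sum\hat O_{ij}$ lies in the natural cone of $\Mc\otimes\Mc'$. So does $\hat E$, and the claim follows.
\end{proof}

\section{World Sheets and Sewing Constraints}\label{sec3}

\subsection{Open-Closed World Sheets}

A \emph{world sheet} is a compact oriented Riemannian surface with corners. Its boundary consists of \emph{physical} boundary and of \emph{state} boundaries, which are either \emph{open} or \emph{closed}. An open boundary is an interval with an isometric collar $[0,\pi]\times[0,\delta)$ whose two sides are physical. A closed boundary is a circle with an isometric collar $(\R/2\pi\Z)\times[0,\delta)$. The corners are the end points of the open boundaries.

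A world sheet is \emph{anchored} if each component has non-empty physical boundary. A \emph{disc} is a world sheet homeomorphic to a disc and without closed boundary. State boundaries are parametrized compatibly with the orientation, and are sewn by $x\mapsto\pi-x$ or $t\mapsto-t$. The mirror image $\overline\Sigma$ is parametrized so that $\overline\Sigma\cup\Sigma$ is the double along the state boundaries.

Let $\Hop$ and $\Hcl$ be Hilbert spaces with antiunitary involutions $\Theta$. Consider vectors $Z(\Sigma)\in\Hop^{\otimes m}\otimes\Hcl^{\otimes n}$, with one factor of the Hilbert tensor product for each state boundary. On a given class of world sheets, the \emph{sewing constraints} are the following conditions.

\begin{enumerate}[label=(Z\arabic*)]
\item $Z$ is invariant under isomorphisms and multiplicative under disjoint union, and $Z(\overline\Sigma)=\Theta^{\otimes(m+n)}Z(\Sigma)$.
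\item Sewing two state boundaries contracts the corresponding factors with the bilinear form $\la\Theta u,v\ra$, whenever both world sheets belong to the class.
\item If $\sigma$ vanishes near the state boundaries, then $Z(\Sigma,e^{2\sigma}g)=e^{cS(g,\sigma)}Z(\Sigma,g)$. Here
\[
S(g,\sigma)=\frac1{24\pi}\Big(\int_\Sigma(|d\sigma|^2+2\mathsf K\sigma)\,dA+2\int_{\partial\Sigma}\mathsf k\sigma\,ds\Big),
\]
with $\mathsf K$ and $\mathsf k$ the Gauss and geodesic curvatures.
\item $Z(\Sigma,g)$ is continuous in the $C^\infty$ topology on metrics which agree on a fixed neighbourhood of the state boundaries.
\end{enumerate}

A \emph{cut} is the middle line of a conformally embedded strip $[0,\pi]\times(-\delta,\delta)$ with physical sides, or of a conformally embedded cylinder. A Weyl transformation makes the embedding isometric. We cut along cuts without further comment, always compensating by the factor in (Z3).

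The \emph{open cap} $C_{op}$ is the half disc $\{|z|\le1,\operatorname{Im}z\ge0\}$, and the \emph{closed cap} $C_{cl}$ is the disc $\{|z|\le1\}$. Each has a fixed rotation invariant conformal metric, equal to $|dz/z|^2$ near $|z|=1$. Sewing a flat strip or cylinder of length $s$ to a cap gives a Weyl transform of the cap, with $S=s/24$ or $S=s/12$ respectively.

\subsection{Boundary Theories}

Suppose $Z$ is defined on discs and $Z(C_{op})\ne0$. Let $\Omega=Z(C_{op})/\|Z(C_{op})\|$. Given a conformal embedding of the half disc into $\Sigma$ which takes the diameter to the physical boundary, we \emph{insert} $u\in\Hop$ as follows. We cut out the half disc and contract with $u$, normalizing so that the insertion of $\Omega$ gives back $Z(\Sigma)$.

A \emph{lapse} is a smooth positive function $N(x,t)$ on $(\R/2\pi\Z)\times[0,s]$ which is even in $x$ and equals $1$ near $t=0$ and $t=s$. Let $S_N$ be the strip $[0,\pi]\times[0,s]$ with the metric $dx^2+N^2dt^2$. We regard its amplitude as an operator from the end $t=0$ to the end $t=s$.

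\begin{defn}\label{defbt}
A \emph{boundary theory} is a solution $(\Hop,\Theta,Z)$ of (Z1)--(Z4) on disjoint unions of discs, together with a unitary Virasoro representation of central charge $c$ on $\Hop$, subject to the following conditions.
\begin{enumerate}[label=(B\arabic*)]
\item $L_0\ge0$, the kernel of $L_0$ is spanned by $Z(C_{op})\neq0$, and $\Theta L_m\Theta=(-1)^mL_m$.
\item $Z(S_N)$ is the evolution operator of $\psi'=-H(N_t)\psi$, where $N_t=N(\cdot,t)$ and $H(f)=T(f)-\frac c{24}\hat f_0$.
\item Let $v$ be a primary vector of weight $h$. Its insertion at a boundary point depends on the embedding of the half disc only through a factor $r^h$, where $r$ is the norm of the derivative at $0$. Let $\phi_v$ be the form on finite energy vectors given by inserting $r^{-h}v$ at the point $(0,0)$ of a flat strip. Then $[L_m,\phi_v]=[L_0,\phi_v]+mh\phi_v$.
\end{enumerate}
\end{defn}

Conditions (B2) and (B3) are the usual Ward identities. By (V2) the operators $H(N_t)$ have the common domain $\operatorname{dom}L_0$. So the evolution operator exists and is a strong limit of products of operators $e^{-\tau H(N_t)}$ \cite[Theorem X.70]{RS}. For $N=1$ it is $e^{-s(L_0-c/24)}$. This operator is therefore Hilbert--Schmidt, and $\Hop$ is a direct sum of lowest weight modules. The weights need not be integers, and the fields $\phi_v$ need not be mutually local.

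From now on we fix a boundary theory. We call a vector $v$ \emph{real} if $\Theta v=v$. Every primary vector is a linear combination of real ones.

\subsection{Open World Sheets of Higher Genus}

\begin{prop}\label{open}
$Z$ has a unique extension to the anchored world sheets without closed boundary which satisfies (Z1)--(Z4).
\end{prop}
\begin{proof}
Choose a finite system $\Gamma$ of disjoint open cuts which divides $\Sigma$ into discs. Replace each cut by two parallel ones, so that no piece is sewn to itself. The contraction $Z(\Sigma,\Gamma)$ of the amplitudes of the pieces then converges absolutely, by the Schwarz inequality. By (Z2) for discs it does not change when a cut is added.

We compare two systems $\Gamma,\Gamma'$ by the standard surgery on arcs \cite{Hat}. Passing to nearby parallel cuts, we may assume that they are in general position. If they are disjoint, their union refines both. Otherwise, follow a cut of $\Gamma'$ from an end point to its first crossing with some $\alpha\in\Gamma$. Add two cuts $\alpha_1,\alpha_2$ which run along this segment and then along the two halves of $\alpha$. The cuts $\alpha,\alpha_1,\alpha_2$ bound a hexagon, so after removing $\alpha$ all pieces are still discs. The number of crossings with $\Gamma'$ has dropped. By induction $Z(\Sigma,\Gamma)=Z(\Sigma,\Gamma')$.

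Conditions (Z1)--(Z3) and uniqueness are now clear. Suppose $g_n\to g$. Isothermal coordinates depend continuously on the metric \cite{ES}. Hence there are diffeomorphisms $f_n\to\mathrm{id}$, trivial near the state boundaries, such that $f_n^*g_n$ is conformal to $g$ near $\Gamma$. So (Z4) follows from (Z3) and from (Z4) for the pieces.
\end{proof}

\section{Local Algebras of Boundary Fields}\label{sec4}

Throughout this section $I=(-\pi/2,\pi/2)$. In the double of a time slice, $I$ is the left half of the slice. The involution $\Theta$ exchanges the two halves, and $\Theta T(f)\Theta=T(f(\pi-\cdot))$.

\subsection{Energy Bounds}

\begin{lem}\label{energy}
Let $v$ be primary of weight $h$, let $\eps>0$ and $m>h+\eps$. Then for $0<\delta\le1$
\[
\|(1+\delta L_0)^{-m}\phi_v(1+\delta L_0)^{-m}\|\le C\delta^{-h-\eps}.
\]
\end{lem}
\begin{proof}
For $r\le1$ let $Y_r(u)$ be the form on finite energy vectors given by inserting $u\in\Hop$ in the flat half disc of radius $r$ about $(0,0)$. For $b>r$ the form $e^{-bL_0}Y_r(u)e^{-bL_0}$ is, up to a scalar, the amplitude of a disc. So it is bounded by a constant times $\|u\|$. By (Z1) we have $Y_r(u)^*=Y_r(\Theta u)$.

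Fix $\lambda>2$, let $r\le1/\lambda$ and put $a=\lambda r/2$. The half discs of radius $r$ about $t=\pm a$ are disjoint and lie inside the half disc of radius $\lambda r$. Up to scale, this configuration does not depend on $r$. By (Z2) there is therefore a constant $C\ge1$, independent of $r$, and a vector $w$ with $\|w\|\le C\|u\|^2$ such that
\[
Y_r(u)^*e^{-2aL_0}Y_r(u)=e^{-aL_0}Y_{\lambda r}(w)e^{-aL_0}.
\]
Fix $E\ge1$. Let $M(r)$ be the supremum of $|\la\psi',Y_r(u)\psi\ra|$ over unit vectors $u,\psi,\psi'$, with $\psi$ and $\psi'$ of energy at most $E$. Then
\[
M(r)\le e^{aE}\sup\|e^{-aL_0}Y_r(u)\psi\|\le e^{aE}\big(C\,M(\lambda r)\big)^{1/2}.
\]
For $n_k=\log M(\lambda^{-k})$ this reads
\[
2^kn_k\le2^{k-1}n_{k-1}+(2/\lambda)^{k-1}E+2^{k-1}\log C .
\]
Taking $b=2$ above gives $n_0\le C_0+4E$. Since $\lambda>2$, summation yields $n_k\le C_1(1+2^{-k}E)$.

Choose $k$ with $E\le2^k<2E$ and recall that $\phi_v=\lambda^{kh}Y_{\lambda^{-k}}(v)$. On energies at most $E$ the form $\phi_v$ is thus bounded by $C_2E^{h\log_2\lambda}$. Take $\lambda$ so close to $2$ that the exponent is at most $h+\eps$. The lemma follows by decomposing both arguments dyadically with respect to $1+\delta L_0$.
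\end{proof}

For $\theta\in\R$ put $\phi_v(\theta)=e^{i\theta L_0}\phi_ve^{-i\theta L_0}$. By the lemma these are continuous forms on $\Dc$. For a test function $k$ put $\phi_v(k)=\int k(\theta)\phi_v(\theta)\,d\theta$. All test functions are real.

\begin{lem}\label{fields}
Let $v,w$ be real primary vectors, with $v$ of weight $h$, and let $k,l\in C_c^\infty(I)$.
\begin{enumerate}[label=\alph*)]
\item $\phi_v(k)$ is a symmetric continuous operator on $\Dc$, and $U(\gamma)\phi_v(\theta)U(\gamma)^*=\gamma'(\theta)^h\phi_v(\gamma(\theta))$.
\item $\phi_v(\theta)\Omega=e^{ih\theta}\exp(e^{i\theta}L_{-1})v$.
\item $\phi_v(k)$ commutes with $\Theta\phi_w(l)\Theta$ on $\Dc$.
\item Let $a>0$, and let $k$ and $l$ be positive approximations of the delta function at $0$. Then $e^{-aH(1)}\phi_v(k)\Theta\phi_w(l)\Theta e^{-aH(1)}$ is bounded. It converges to the amplitude of the flat strip $[0,\pi]\times[-a,a]$ with $v$ and $w$ inserted at $(0,0)$ and $(\pi,0)$.
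\end{enumerate}
\end{lem}
\begin{proof}
a) The relation $[\Lambda,\phi_v(k)]=i\phi_v(k')$ lets us move powers of $\Lambda$ from one side to the other in Lemma \ref{energy}. So $\phi_v(k)$ preserves $\Dc$. By (B3),
\[
i[T(f),\phi_v(\theta)]=(f\partial_\theta+hf')\phi_v(\theta).
\]
This integrates to the stated formula for flows, and flows generate the group.

b) Let $\xi(\tau)$ be the vector obtained by inserting $v$ at $z=\tau\in(-1,1)$ in $C_{op}$, with $r$ measured in the metric $|dz|^2$, and dividing by $\|Z(C_{op})\|$. It is continuous in $\tau$, and $\xi(0)=v$. For $\tau>0$ we have $\xi(\tau)=\tau^{L_0-h}\phi_v\Omega$. The case $m=-1$ of (B3) gives $\xi'=L_{-1}\xi$. Comparing $L_0$-components shows that $\xi(\tau)=e^{\tau L_{-1}}v$, which proves b). By applying $\Theta$, the formula holds for $\tau<0$ as well. In particular $\xi$ extends holomorphically to $|\tau|<1$.

c), d) Take a flat strip of length $2a$ with half discs of radius $r<\min(a,1)$ about $(0,0)$ and $(\pi,0)$. Insert $v$ and $w$ in these half discs at the times $\tau$ and $\tau'$. By the proof of b), the amplitude extends to a holomorphic operator valued function $G(\tau,\tau')$ on $|\tau|,|\tau'|<r$. By (Z2), for real $\tau\ne\tau'$ it is the time ordered product of the two fields. Each ordered product is holomorphic when the real parts are ordered accordingly, and its boundary value on the imaginary axes is the product of the real time fields.

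Hence for $k,l$ supported in $(-r,r)$ both orders of the smeared fields are given by the same integral of $G$. This proves d), and it proves c) for such $k,l$. The general case of c) follows by conjugating with diffeomorphisms supported in $I$ and in $\pi-I$.
\end{proof}

\subsection{Damped Fields}

Let $v$ be a real primary vector and $k\in C_c^\infty(I)$. Choose $g\in C_c^\infty(I)$ with $g\ge0$ and $g=1$ near the support of $k$, and choose an even $\chi\in C_c^\infty(\R)$. Put
\[
U_s=e^{isT(g)},\qquad K=\int\chi(s)U_s\,ds,\qquad x=K\phi_v(k)K .
\]
We call the symmetric operator $x$ on $\Dc$ a \emph{damped field}.

\begin{lem}\label{damped}
For $R=(1+\delta\Lambda)^{-1}$ and $0<\delta\le1$ we have
\[
\|xR\|\le C\delta^{-1/10},\qquad\|[x,R]\|\le C\delta^{2/5}.
\]
\end{lem}
\begin{proof}
Put $\eps=1/20$ and $\phi=\phi_v$. The symbol $\lesssim$ hides constants independent of $\delta$. By (V3) we can choose $c_0$ with $T(g)+c_0\ge1$. Put $Q=T(g)+c_0+\delta\Lambda$.

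\emph{Step 1.} Apply (V2) to $g+\delta$. Here $\delta\le\lambda\le2\delta$, so $Q$ is conjugate to an operator $\lambda L_0+\kappa'\ge1+\delta L_0$. On the support of $k$ the conjugating diffeomorphism has slope $\lambda/(1+\delta)$. By Lemma \ref{fields} a) the field acquires a factor of order $\delta^h$. Lemma \ref{energy} then gives $\|Q^{-m}\phi(k)Q^{-m}\|\lesssim\delta^{-\eps}$ for an integer $m$, and the same for all derivatives of $k$. Since $[Q,\phi(k)]=i(1+\delta)\phi(k')$, we can move powers of $Q$ to the right. With $M=2m+2$ we get
\[
\|Q^2\phi(k)Q^{-M}\|\lesssim\delta^{-\eps}.
\]

\emph{Step 2.} Put $\Lambda_s=U_s^*\Lambda U_s$. For a smooth compactly supported $\Dc$-valued function $\psi(s)$, integration by parts gives
\[
Q\int U_s\psi(s)\,ds=\int U_s(i\partial_s+c_0+\delta\Lambda_s)\psi(s)\,ds .
\]
By (V1), $\Lambda_s$ and its $s$-derivatives have the form $T(f)$ plus a scalar, with bounds uniform on the support of $\chi$. Iterating $M$ times gives $\|Q^MK\psi\|\lesssim\|(1+\delta\Lambda)^M\psi\|$. Together with step 1,
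\begin{equation}\label{est1}
\|Q^2\phi(k)K\psi\|\lesssim\delta^{-\eps}\|(1+\delta\Lambda)^M\psi\| .
\end{equation}

\emph{Step 3.} We have $[\Lambda,K]=\int\chi(s)U_s(\Lambda_s-\Lambda)\,ds$. Up to a bounded scalar, $\Lambda_s-\Lambda=T(b)$ with $b=1/\gamma_s'-1$, where $\gamma_s$ is the flow of $g$. Now
\[
\log\gamma_s'=\int_0^sg'\circ\gamma_u\,du,\qquad |g'|\lesssim\sqrt g,\qquad g\circ\gamma_u=\gamma_u'g\lesssim g .
\]
Hence $|b|\lesssim\sqrt g$. It follows that $b$ and $\tilde b=g'b-(g+\delta)b'$ are both bounded in absolute value by $C\delta^{-1/2}(g+\delta)$.

Applying (V3) to $C\delta^{-1/2}(g+\delta)\pm b$ gives $\pm T(b)\lesssim\delta^{-1/2}Q$, and likewise for $\tilde b$. Up to a bounded scalar, $i[Q,T(b)]=T(\tilde b)$. The identity
\[
Q^{1/2}T(b)Q^{-3/2}=Q^{-1/2}T(b)Q^{-1/2}+Q^{-1/2}[Q,T(b)]Q^{-3/2}
\]
now yields
\begin{equation}\label{est2}
\|[\Lambda,K]\xi\|\lesssim\delta^{-1/2}\|Q^2\xi\| .
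\end{equation}

\emph{Step 4.} Put $B=[\Lambda,K]\phi(k)K$. On $\Dc$ we have $[\Lambda,x]=B-B^*+iK\phi(k')K$. Apply \eqref{est1} and \eqref{est2} with $\delta=2^{-j}$ to the spectral subspace $2^j\le\Lambda<2^{j+1}$, and sum over $j$. This shows that $x\Lambda^{-1/10}$, $K\phi(k')K\Lambda^{-1/10}$ and $B\Lambda^{-3/5}$ are bounded. The first claim follows, and so does the second, because $[x,R]=\delta R[\Lambda,x]R$.
\end{proof}

\begin{prop}\label{algebra}
Damped fields are essentially self-adjoint. Let $\Mc$ be the von Neumann algebra generated by their resolvents and by the $e^{iT(f)}$ with $f\in C_c^\infty(I)$. Then $\Theta\Mc\Theta\subset\Mc'$. Moreover $U(\gamma)\Mc U(\gamma)^*\subset\Mc$ whenever $\gamma(I)\subset I$.
\end{prop}
\begin{proof}
Let $\xi\in\operatorname{dom}x^*$. Then $R\xi\in\operatorname{dom}\Lambda\subset\operatorname{dom}\bar x$, and $\bar xR\xi=Rx^*\xi+[x,R]\xi$ tends to $x^*\xi$ as $\delta\to0$. So $\bar x=x^*$.

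Let $y=\Theta x'\Theta$ for a second damped field $x'$. By Lemma \ref{fields} a) and c), $x$ and $y$ commute on $\Dc$. Commuting one factor $R$ past $x$ and one past $y$, we find from Lemma \ref{damped} that
\[
RxR\cdot RyR=R^2xyR^2+O(\delta^{3/10})
\]
in norm. So the commutator of the bounded self-adjoint operators $RxR$ and $RyR$ tends to zero in norm, and so does the commutator of their resolvents. These operators converge to $x$ and $y$ on the core $\Dc$, hence in the strong resolvent sense. Therefore $\bar x$ and $\bar y$ commute strongly.

For $f$ supported in $\pi-I$ the unitary $e^{iT(f)}$ preserves $\Dc$, and it commutes there with $x$ and with every $T(f_1)$ supported in $I$. This proves $\Theta\Mc\Theta\subset\Mc'$.

Finally, $a\in\Mc'$ if and only if $a$ commutes with the $e^{iT(f)}$ for $f\in C_c^\infty(I)$ and satisfies
\[
\la\phi_v(k)\psi',a\psi\ra=\la a^*\psi',\phi_v(k)\psi\ra
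\]
for all $v$, all $k\in C_c^\infty(I)$ and all $\psi,\psi'\in\Dc$. For necessity let $\chi$ tend to a delta function, so that $K\to1$ on $\Dc$. For sufficiency note that the same relation then holds for $x$, and that $x^*=\bar x$. The last claim follows from this description of $\Mc'$ and covariance.
\end{proof}

\subsection{Modular Theory}

\begin{prop}\label{modular}
The vector $\Omega$ is cyclic and separating for $\Mc$, and the modular conjugation is $\Theta$. For $\ell>0$ the operator $e^{-\ell L_0}$ is a positive kernel.
\end{prop}
\begin{proof}
\emph{M\"obius covariance.} Put $\Delta_0=e^{-2\pi T(\cos)}$. For a real quasi-primary vector $w$ of weight $h$ and $k\in C_c^\infty(I)$ put
\[
w(k)=\int k(\theta)e^{ih\theta}\exp(e^{i\theta}L_{-1})w\,d\theta .
\]
These vectors span a dense subspace invariant under $\Delta_0^{it}$, hence a core for $\Delta_0^{1/2}$.

A M\"obius map $\mu$ acts by $e^{zL_{-1}}w\mapsto\mu'(z)^he^{\mu(z)L_{-1}}w$. For $0\le\alpha\le1/2$, the operator $\Delta_0^\alpha$ acts as the elliptic map with fixed points $\pm i$ which carries the arc $e^{iI}$ through the unit disc. Thus $\Delta_0^{1/4}$ acts by $z\mapsto(z-1)/(z+1)$, and $\Delta_0^{1/2}$ acts by $z\mapsto-1/z$.

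It follows that $\Theta\Delta_0^{1/2}w(k)=w(k)$. Let $W$ be the M\"obius unitary which the first of these two maps conjugates to $z\mapsto e^{-\ell}z$. It contracts $I$ into itself, and
\begin{equation}\label{bdl}
\Delta_0^{1/4}W\xi=e^{-\ell L_0}\Delta_0^{1/4}\xi .
\end{equation}
This holds for $\xi=w(k)$, and by closure for all $\xi\in\operatorname{dom}\Delta_0^{1/2}$. It is the identity of \cite{BDL}.

\emph{Cyclicity.} Let $\Kc_0$ be the closed real span of the vectors $w(k)$, where $w$ is primary or $w=L_{-2}\Omega$. It is a standard subspace of the M\"obius subrepresentation $\mathcal E$ generated by these $w$, and its Tomita operator is $\Theta\Delta_0^{1/2}$. The vectors $w(k)$ are multiples of $\phi_w(k)\Omega$ or $T(k)\Omega$. By spectral truncation and the limit $K\to1$ they lie in $\Kc=\overline{\Mc_{sa}\Omega}$.

So $\overline{\Mc\Omega}$ contains all primary vectors. By the Reeh--Schlieder theorem, the $e^{iT(f)}$ with $f\in C_c^\infty(I)$ generate a whole Virasoro module from its primary vector. Hence $\Omega$ is cyclic. It is separating because it is cyclic for $\Theta\Mc\Theta\subset\Mc'$.

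\emph{The modular objects.} Let $\Delta,J$ be the modular objects. The space $\Kc$ contains $\Kc_0$ and is symplectically orthogonal to $\Theta\Kc_0$. So the projection onto $\mathcal E$ maps $\Kc$ into $\Kc_0$. Hence $\Delta$ and $J$ agree with $\Delta_0$ and $\Theta$ on $\mathcal E$.

We claim that a unitary $z$ which normalizes $\Mc$ and is the identity on $\mathcal E$ equals $1$. Let $f\in C_c^\infty(I)$. The operators $T(f)$ and $zT(f)z^*$ are affiliated with $\Mc$ and agree on $\Omega$. So they agree on $\Mc'\Omega$. This space contains the vectors $\int\rho(s)e^{isL_0}a\Omega\,ds$, for $a\in\Theta W\Mc W^*\Theta$ and $\rho$ smooth with small support. By cyclicity these span a core for $L_0$, and hence for $T(f)$. So $z$ commutes with $T(f)$. It also fixes the primary vectors, and the claim follows from the Reeh--Schlieder theorem.

Applying the claim to $\Delta^{it}\Delta_0^{-it}$ gives $\Delta=\Delta_0$. The subalgebra $\Theta\Mc\Theta$ of $\Mc'$ is then invariant under the modular group and has $\Omega$ as a cyclic vector. By Takesaki's theorem \cite{Tak} it equals $\Mc'$. The claim now applies to $J\Theta$ and gives $J=\Theta$.

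Finally, \eqref{bdl} gives $e^{-\ell L_0}\Delta^{1/4}a_{\alpha\beta}\Omega=\Delta^{1/4}Wa_{\alpha\beta}W^*\Omega$, and $W\Mc W^*\subset\Mc$. So $e^{-\ell L_0}$ preserves every $\Pc_n$.
\end{proof}

\section{Consistent Correlators from Boundary Data}\label{sec5}

\subsection{Reflection Positivity along Circles}

Call a world sheet $A$ a \emph{lasso} if it is an annulus with one closed boundary and with exactly one open boundary on its other boundary circle. For lassos $A,A'$, Proposition \ref{open} defines the Hilbert--Schmidt operator $Z(\overline A\cup A')$ on $\Hop$, where we sew along the closed boundaries. On formal linear combinations of pairs $(A,u)$ with $u\in\Hop$ we get a Hermitian form
\begin{equation}\label{form}
\la(A,u),(A',u')\ra=\la u,Z(\overline A\cup A')u'\ra .
\end{equation}
Any solution of the sewing constraints has to reproduce this form.

\begin{theo}\label{rp}
The form \eqref{form} is positive semidefinite.
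\end{theo}

We first reduce the statement to annuli of a convenient shape.

\begin{lem}\label{dense}
If $S$ is a disc with two open boundaries, then $Z(S)$ has dense range.
\end{lem}
\begin{proof}
Choose a submersion $x:S\to[0,\pi]$ which equals the collar coordinate near both ends and equals $0$ and $\pi$ on the two sides. Choose it so that $x$, respectively $\pi-x$, extends to a smooth odd function on the Schottky double. Take a coordinate $t$ which is constant on the gradient lines of $x$ and is flat near both ends. Then $S$ is a Weyl transform of some $S_N$.

The adjoint of $Z(S_N)$ has the same form, so it suffices to prove injectivity. Up to a scalar factor, the evolution is $\psi'=-P(t)\psi$ with $P=H(N_t)+C\ge1$. By (V3) we have $P'\le C'P$. For $q=\la\psi,P\psi\ra/\|\psi\|^2$ the Schwarz inequality gives $q'\le C'q$. Since $(\log\|\psi\|)'=-q$, a non-zero solution never vanishes.
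\end{proof}

Use coordinates $(y,t)$ on the collar of a closed boundary, with $y$ the distance to the boundary. Consider an annulus with one closed and one physical boundary circle. Call it \emph{$\eta$-special} if for some $\tau>0$ these coordinates extend to a conformal embedding of the rectangle $[0,\eta]\times[-\tau,\tau]$ whose side $y=\eta$ is physical. We mark the point $(\eta,0)$.

\begin{lem}\label{special}
Let $A$ be a lasso, let $u\in\Hop$, and let $\eta$ be smaller than the width of the closed collar. There is a pair $(A^0,u^0)$ with the same pairings \eqref{form} as $(A,u)$ and with the following property. The vector $u^0$ is a limit of linear combinations of amplitudes of discs $F$ with one real primary insertion, such that $A^0\cup F$ is $\eta$-special and the insertion is at the marked point.
\end{lem}
\begin{proof}
Take a cut parallel to the open boundary of $A$. Push it into the collar so that it crosses the segment $[0,\eta]\times\{0\}$ once and separates $(\eta,0)$ from the closed boundary. Then $A=A^0\cup S$ for a lasso $A^0$ and a strip $S$. Put $u^0=Z(S)u$.

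Let $F_0\subset S$ be a thin neighbourhood of the cut and of the part of the segment lying in $S$, chosen to end along $y=\eta$ near $(\eta,0)$. Declare its new boundary to be physical. Then $A^0\cup F_0$ is $\eta$-special.

Remove a small flat half disc about the marked point. What remains of $F_0$ is a strip. Refill the half disc with $S_N\cup C_{op}$ and insert a real primary $v$ at the centre of the cap. Here we allow all lapses $N$ on a fixed time interval which equal $1$ near $x=\pi/2$. The annulus is still $\eta$-special, since a thin enough rectangle avoids the region where $N\ne1$. By Lemma \ref{dense} it remains to show that the vectors $Z(S_N)v$ span a dense subspace.

Let $\xi$ be orthogonal to all of them. Take $N=1+\sum_j\eps_j\rho_j(t)f_j(x)$, where the $\rho_j$ have disjoint supports and the $f_j$ are even and vanish near $\pm\pi/2$. Differentiating once in each $\eps_j$ gives
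\[
\la\xi,e^{-(s-t_n)L_0}H(f_n)\cdots e^{-(t_2-t_1)L_0}H(f_1)e^{-t_1L_0}v\ra=0
\]
for $0<t_1<\dots<t_n<s$. The left side is holomorphic in the $t_j$ and $2\pi i$-periodic in each of them. Its Fourier coefficients separate the modes of the $f_j$, and any given mode of $f_j$ can be chosen non-zero. So $\xi$ is orthogonal to the Virasoro module generated by $v$. As $v$ is arbitrary, $\xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rp}]
The form is continuous in the vectors $u$. By Lemma \ref{special} it suffices to consider finitely many $\eta$-special annuli $A_i$ with real primary insertions $v_i$. We have to show that the matrix $Z_{ij}$ of amplitudes of $A_i\cup\overline{A_j}$, with these insertions, is positive semidefinite.

\emph{Coordinates.} On each $A_i$ choose a submersion $y:A_i\to[0,\eta]$. We require that it equals the flat coordinate near the closed boundary and on a common smaller rectangle. We also require that $\eta-y$ vanishes on the physical boundary and extends to a smooth odd function on the double. Extend $t$ from the closed boundary by making it constant on gradient lines.

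Then $A_i$ is a Weyl transform of the annulus with metric $dy^2+N_i^2dt^2$, where $N_i=1$ near the closed boundary and on the rectangle. The action $S$ is local, so this Weyl transformation multiplies $Z_{ij}$ by a factor $p_ip_j$ with $p_i>0$. We ignore all factors of this form, and we rescale so that the total width is $\pi$.

Now $A_i\cup\overline{A_j}$ is the quotient of a strip. Its lapse $N_{ij}$ is given by $N_i$ on the left half and by the mirror image of $N_j$ on the right half. It equals $1$ near $x=\pi/2$ and near $t=0$. Cut at three times close to $t=0$. For a small $a>0$ we obtain
\begin{equation}\label{tr}
Z_{ij}=\Tr\big(e^{-aL_0}E_{ij}F_{ij}\big).
\end{equation}
Here $E_{ij}$ is the evolution operator of $\psi'=-T(N_{ij,t})\psi$, and $F_{ij}$ is the flat strip of Lemma \ref{fields} d) with insertions $v_i$ and $v_j$. Both are Hilbert--Schmidt.

\emph{Making the lapse minimal in the middle.} Let $w$ be a vector field which is odd under $\theta\mapsto-\theta$ and under $\theta\mapsto\pi-\theta$. Choose it to be supported in a neighbourhood of $\pm\pi/2$ on which all lapses equal $1$. Choose it also with $w'\ge-1$ everywhere and $w'=-1$ near $\pm\pi/2$.

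Let $\gamma$ be the time $s$ flow of $w$, where $\delta=e^{-s}$ is smaller than the minimum of all the lapses, and put $V=e^{isT(w)}$. Then $V$ commutes with $\Theta$, and $V\Mc V^*=\Mc$. Moreover $\gamma_*N_{ij,t}\ge\delta$, with equality near $\pm\pi/2$. By (V1),
\[
VT(N_{ij,t})V^*=\delta L_0+T(f_{i,t})+\Theta T(f_{j,t})\Theta+\kappa ,
\]
where $0\le f_{i,t}\in C_c^\infty(I)$ and the scalar $\kappa$ does not depend on $i$ and $j$.

\emph{Positivity.} By (V3), $e^{-\tau T(f_{i,t})}$ is a bounded element of $\Mc$. Proposition \ref{modular} and Trotter's formula show that $Ve^{-\tau T(N_{ij,t})}V^*$ is a positive kernel. Taking products and strong limits, so is $VE_{ij}V^*$. The same argument with the lapse $1$ applies to $Ve^{-aL_0}V^*$.

By Lemma \ref{fields} d), $F_{ij}$ is a positive multiple of a limit of operators
\[
e^{-aL_0}\phi_{v_i}(k)\,\Theta\phi_{v_j}(k)\Theta\, e^{-aL_0}.
\]
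On $\Dc$, each $\phi_{v_i}(k)$ is a strong limit of damped fields, and these are strong limits of their spectral truncations $a_i\in\Mc_{sa}$. So $F_{ij}$ is a positive multiple of an iterated weak limit of kernels $e^{-aL_0}a_i\Theta a_j\Theta e^{-aL_0}$. Hence $VF_{ij}V^*$ is a positive kernel.

For complex numbers $z_i$ the family $z_i\bar z_j$ is a positive kernel too. Conjugating by $V$ inside \eqref{tr} and applying Lemma \ref{trace} gives $\sum z_i\bar z_jZ_{ij}\ge0$.
\end{proof}

\subsection{The Closed State Space}

Call an extension of $Z$ to anchored world sheets \emph{minimal} if the vectors $Z(A)u$, for $A$ a lasso and $u\in\Hop$, span a dense subspace of $\Hcl$.

\begin{theo}\label{main1}
Every boundary theory has a minimal extension to all anchored world sheets which satisfies (Z1)--(Z4). It is unique up to a unique unitary of $\Hcl$. There is a self-adjoint operator $D\ge0$ on $\Hcl$ such that sewing a flat cylinder of length $s$ to a closed boundary acts by $e^{-s(D-c/12)}$.
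\end{theo}
\begin{proof}
\emph{Construction.} Let $\Hcl$ be the Hilbert space obtained from \eqref{form} by dividing out null vectors and completing. Write $\iota_A(u)$ for the class of $(A,u)$, and $\Hcl^0$ for the span of these classes. Put $\Theta\iota_A(u)=\iota_{\overline A}(\Theta u)$. The map $\iota_A$ is bounded. It is even Hilbert--Schmidt, because a short flat strip can be split off at the open boundary.

Let $\Sigma$ be anchored. Join each closed boundary to the physical boundary by an arc, with the arcs disjoint, and cut along the boundary of a neighbourhood of the arc and the circle. This writes $\Sigma=\Sigma_0\cup A_1\cup\dots\cup A_n$, where the $A_j$ are lassos and $\Sigma_0$ has no closed boundary. Define
\[
Z(\Sigma)=(1\otimes\iota_{A_1}\otimes\dots\otimes\iota_{A_n})Z(\Sigma_0).
\]
Contract the closed factors with vectors $\iota_{A_j'}(u_j)$. By Proposition \ref{open} the result is the amplitude of $\Sigma\cup A_1'\cup\dots\cup A_n'$, contracted with the $u_j$. So $Z(\Sigma)$ does not depend on the cuts.

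Conditions (Z1), (Z3) and sewing along open boundaries are inherited from Proposition \ref{open}. Contracting two closed factors replaces $\iota_{A_j}\otimes\iota_{A_l}$ by $Z(A_j\cup A_l)$, so (Z2) for closed boundaries also reduces to that proposition. The norm of $Z(\Sigma,g)-Z(\Sigma,g')$ is expressed by amplitudes of doubles, which gives (Z4). In any other minimal extension $Z'$, the assignment $\iota_A(u)\mapsto Z'(A)u$ defines a unitary that intertwines all amplitudes. This proves uniqueness.

\emph{The Hamiltonian.} Let $P_s$ be $e^{-cs/12}$ times the operation of sewing on a cylinder of length $s$. This is a symmetric semigroup on $\Hcl^0$, and it is weakly continuous by (Z4). We claim that $\la\xi,P_s\xi\ra$ is bounded in $s$ for each $\xi\in\Hcl^0$.

There is a positive diffeomorphism invariant function $\zeta$ of metrics on the sphere which transforms as in (Z3). For example, take $(\det'\Delta_g/\mathrm{Area})^{-c/2}$, by Polyakov's formula \cite{OPS}. Normalize it by $\zeta(\overline{C_{cl}}\cup C_{cl})=1$.

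Given two disjoint parametrized round discs in the sphere, choose a conformal metric for which both are closed caps. Replace the caps by vectors in $\Hcl^0$, and divide the amplitude by $\zeta$. The quotient depends only on the vectors and on the M\"obius class of the configuration, and it is continuous in the configuration. For the discs $|z|\le1$ and $|z|\ge e^s$, filled with $\xi$ and $\Theta\xi$, it equals $\la\xi,P_s\xi\ra$.

For $s\ge2$, cut the sphere along the round circle with diameter $[-2,e^s/2]$, using a M\"obius parametrization. This circle separates the two discs. The two sides $E_1,E_2$ are Weyl transforms of $C_{cl}$, so
\[
\zeta(E_1\cup E_2)^2=\zeta(\overline{E_1}\cup E_1)\,\zeta(\overline{E_2}\cup E_2).
\]
By the Schwarz inequality in $\Hcl$, $|\la\xi,P_s\xi\ra|^2$ is at most the product of the quotients for the two doubles. The first double consists of the unit disc and its mirror image in the circle. As $s\to\infty$ the circle converges to the line $\operatorname{Re}z=-2$, so the first quotient stays bounded. The map $z\mapsto e^s/z$ shows the same for the second. This proves the claim.

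Iterating $\|P_s\xi\|^2\le\|\xi\|\,\|P_{2s}\xi\|$ now gives $\|P_s\xi\|\le\|\xi\|$. So $P_s$ extends to a strongly continuous semigroup of self-adjoint contractions, that is, $P_s=e^{-sD}$ with $D\ge0$.
\end{proof}

Let $B_T\in\Hcl$ be $e^{-cT/12}$ times the amplitude of the flat cylinder of length $T$ with one closed and one physical end. Then $B_{T+s}=e^{-sD}B_T$.

\begin{cor}\label{cardy}
For every boundary theory there is a positive measure $\mu$ on $[0,\infty)$ such that for all $\beta>0$
\[
\Tr_{\Hop}e^{-\beta(L_0-c/24)}=\int e^{-\frac{2\pi^2}{\beta}\left(E-\frac c{12}\right)}\,d\mu(E).
\]
In particular $e^{-\pi^2c/6\beta}\Tr e^{-\beta(L_0-c/24)}$ decreases to a finite limit as $\beta$ decreases to $0$.
\end{cor}
\begin{proof}
By (Z3) the left side is the amplitude of a flat annulus of circumference $2\pi$ and length $T=2\pi^2/\beta$. This equals $e^{cT/12}\|B_{T/2}\|^2$. Now apply the spectral theorem to $D$.
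\end{proof}

The theorem also produces orbifolds without assuming that twisted sectors exist. Let a compact group $G$ act unitarily on $\Hop$, commuting with $\Theta$ and the $L_m$ and fixing all disc amplitudes. Project all amplitudes to $\Hop^G$. If all but one of the factors of an invariant tensor are projected to $\Hop^G$, the last factor lies in $\Hop^G$ too. Hence (Z2) survives, $\Hop^G$ is a boundary theory, and Theorem \ref{main1} gives it a bulk.

\subsection{Compact Theories}

A \emph{compact planar theory} is a solution $Z'$ of (Z1)--(Z4) on all world sheets of genus zero, with state spaces $\Hop$ and $\Hcl'$, subject to two conditions. Its disc amplitudes form a boundary theory. Its flat cylinders act by $e^{-s(D'-c/12)}$, where $D'\ge0$ and $\ker D'$ is spanned by $Z'(C_{cl})\neq0$. Here (Z2) includes the Cardy condition on the annulus, but nothing is assumed about the torus.

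\begin{theo}\label{main2}
For a compact planar theory, $\Hcl'$ is canonically the space $\Hcl$ of Theorem \ref{main1}. The theory has a unique extension to all world sheets which satisfies (Z1)--(Z4). This extension is determined by the disc amplitudes.
\end{theo}
\begin{proof}
Let $Z$ be the extension of the disc amplitudes given by Theorem \ref{main1}. Cutting into discs shows that $Z'=Z$ on anchored planar world sheets without closed boundary. Since $\overline A\cup A'$ is planar, the map $\iota_A(u)\mapsto Z'(A)u$ is an isometry $\Hcl\to\Hcl'$. Under it, $Z'=Z$ on all anchored planar world sheets.

Put $\mathbf 1=Z'(C_{cl})$. The inner product $\la\mathbf 1,B_T\ra$ is the amplitude of a disc without state boundary. This is a positive multiple of $\|Z(C_{op})\|^2$, by (Z3). Hence
\begin{equation}\label{shrink}
\lim_{T\to\infty}B_T=\gamma\mathbf 1\qquad\text{with }\gamma>0 .
\end{equation}
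Choose a closed cap in a cylinder and replace it by $B_T$. The resulting world sheet is anchored, so its amplitude lies in $\Hcl\otimes\Hcl$. By \eqref{shrink} these amplitudes converge to $\gamma$ times the amplitude of the cylinder, which has dense range in $\Hcl'$. So $\Hcl=\Hcl'$.

Given any $\Sigma$, divide it by closed cuts into planar pieces, none of which is sewn to itself, and contract their amplitudes. We compare two such decompositions. Choose $n$ disjoint closed caps which avoid all the cuts, such that every piece of either decomposition contains a cap. Replace each cap by $B_T$. All pieces are now anchored, so by Theorem \ref{main1} both contractions equal the amplitude of $\Sigma$ with its caps replaced by $B_T$. By \eqref{shrink} they converge to $\gamma^n$ times the original contractions. These therefore agree, and they define $Z'(\Sigma)$.

Conditions (Z1)--(Z3) and uniqueness follow, and (Z4) is proved as in Proposition \ref{open}. We have also expressed $\gamma^nZ'(\Sigma)$ as a limit of anchored amplitudes. Finally $\gamma=\lim\|B_T\|^2/\la\mathbf 1,B_T\ra$ is determined by the boundary theory, and hence so is $Z'$.
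\end{proof}

\section{Conclusion}

We have shown that the bulk of a unitary conformal field theory is constructed from any one of its boundary theories, with no finiteness assumption on the chiral algebra. In the rational case this rests on semisimplicity. Here that role is played by the self-duality of the natural cone of the half strip algebra.

Three questions are left open. First, our input consists of convergent amplitudes for all discs. The formulation in \cite{Maz} starts from four-point crossing alone, and we have not derived the former from the latter. Second, we have not characterized the boundary theories whose bulk is compact. By \eqref{shrink} it is necessary that the limit in Corollary \ref{cardy} is positive. Third, we have worked with a single boundary condition. One expects that two boundary theories have the same bulk exactly when they are joined by boundary changing fields, as in the Morita theory of the rational case.

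\end{document}
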